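# On the classification of open simply connected 5-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify, up to diffeomorphism and up to homeomorphism, all open 5-manifolds which are simply connected and simply connected at infinity. There is no restriction on the space of ends and no finiteness condition on homology. The invariants are the second proper homology module, the second Stiefel–Whitney class, a linking form in controlled algebra and, for topological manifolds, the Kirby–Siebenmann class. We determine which invariants occur. In particular, two such smooth manifolds are diffeomorphic as soon as they have the same proper homotopy type. For one end, the invariants reduce to the Stiefel–Whitney class and the intersection pairing on ordinary chains.

## Introduction

Smale [Sm] and Barden [Ba] showed in the 1960s that a closed simply connected 5-manifold is determined up to diffeomorphism by its second homology group, its second Stiefel–Whitney class and its linking form. In particular its diffeomorphism type depends only on its homotopy type.

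For open manifolds of infinite type there are few results of this kind. The model is the Kerékjártó–Richards classification of surfaces [Ri], which has an analogue for infinite connected sums of closed 3-manifolds taken from a finite list [BBM]. In dimensions $\geq5$ Stallings [St] characterized Euclidean space. The proper $h$-cobordism theorem [Si] and proper surgery [Ta] compare the manifolds within one proper homotopy type, but they do not tell which proper homotopy types exist or how to distinguish them.

This last problem is already difficult for very simple polyhedra. Proper homology takes values in modules over a category of controlled matrices which depends on the space of ends [BQ]. These modules can have projective dimension 2, and even a Moore space need not be determined by its homology [ADMQ], [ACMQ]. Muro [Mu] introduced quadratic functors in controlled algebra and used them to classify locally compact $(n-1)$-connected polyhedra of dimension $\leq n+2$, for $n\geq3$ and at most three ends. The case $n=2$, which is the one related to simply connected manifolds, and general spaces of ends were left aside there.

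In this paper we prove a Smale–Barden theorem for all open 5-manifolds $M$ which are *properly 1-connected*. This means that $M$ is simply connected and that every compact set $C$ lies in a compact set $C'$ such that all loops in $M-C'$ contract in $M-C$. The space of ends may be any non-empty closed subset of the Cantor set. We associate with $M$ a triple
$$(\mathcal H_2M,\;w_M,\;b_M),\qquad b_M\in Q(\mathcal H_2M).$$
Here $\mathcal H_2M$ is the proper homology module, $w_M$ is the second Stiefel–Whitney class, and $b_M$ is a *controlled linking form*. The functor $Q$ is derived from the controlled Whitehead functor of [Mu], and we describe it by matrices in Chapter 1.

Our main result, Theorem 4.1.1, says that this triple determines a smooth $M$ up to diffeomorphism. The triples which occur are exactly the nonsingular ones satisfying Rokhlin's congruence at the spin ends. In the topological category one has to add the Kirby–Siebenmann class. It follows that properly homotopy equivalent smooth manifolds of this kind are diffeomorphic.

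For one end, controlled algebra can be eliminated from the answer. Theorem 4.2.2 says that $M$ is then classified by its ordinary chain complex together with $w_M$ and the class
$$\Delta_M\in H^5(M\times M;\mathbb Z)$$
dual to the diagonal. Thus the manifolds with torsion homology correspond to the nondegenerate skew-symmetric forms on countable torsion groups. The spin manifolds with $H_3=0$ and with $H_2$ a given countable torsion-free group $H$ correspond to the orbit set
$$\operatorname{Ext}(\wedge^2H,\mathbb Z)/\operatorname{Aut}(H).$$
This invariant has no counterpart for closed manifolds. For $H=\mathbb Q^2$ it distinguishes a continuum of homotopy equivalent manifolds.

In Chapter 2 we define the invariants and realize them by means of formations, in the sense of Novikov and Ranicki [Ra], and Freedman's classification of 4-manifolds. In Chapter 3 we prove that they are complete. We follow the plan of Kreck's modified surgery [Kr], which he applied to $h$-cobordisms between simply connected 4-manifolds in [Kr2]: first find a cobordism, then improve it to an $h$-cobordism. The new difficulty is in the first step. The compact pieces of the cobordism need not fit together, because of classes of order 2 coming from different ends. We remove this obstruction by changing the given isomorphism of homology modules. Chapter 4 contains the classification theorems. Two algebraic propositions are proved in the appendices.

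The condition at infinity cannot simply be dropped, since every finitely presented group is the fundamental group at infinity of a simply connected open 5-manifold. We also do not give a list of building blocks like Barden's. Remark 4.1.3 explains why none should be expected.

# Chapter 1. Controlled algebra and linking forms

We first recall the controlled algebra that we need. Then we define linking forms and relate them to formations.

## 1.1. Controlled modules

Throughout, $T$ is a locally finite tree with root $o$ in which every vertex has a child. We write $|v|$ for the distance from $v$ to the root, $v^+$ for the set of children of $v$, and $u\geq v$ if $v$ lies on the arc from $o$ to $u$. The space of ends is $\mathfrak F$, and $\mathfrak F_v$ is the set of ends above $v$. "Almost all" means all but finitely many.

A *free module* is a free abelian group $P$ with a basis and a finite-to-one *height function* from the basis to the vertices of $T$. A matrix is *controlled* if, for every $n$, almost all of its non-zero entries join two basis elements whose heights lie above a common vertex of level $n$. This is the category $\mathbf{ab}(T)$ of [BQ] and [Mu, §1.2]. Transposition gives a duality $P\mapsto P^*$, where $P^*$ is spanned by the dual basis. We denote by $\operatorname{Sym}(P)$ the group of symmetric controlled matrices $P^*\to P$.

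A *system* $A$ consists of abelian groups $A_v$ and compatible homomorphisms $A_u\to A_v$ for $u\geq v$, which we omit from the notation. A morphism $A\to A'$ is given by an increasing function $m$ with $m(0)=0$ and compatible homomorphisms $A_u\to A'_v$ for $u\geq v$, $|u|\geq m(|v|)$. Two such families are identified if they agree after enlarging $m$. The morphism is *strict* if $m$ is the identity.

Systems form an abelian category. Every morphism becomes strict after replacing its source by an isomorphic system, and kernels and cokernels of strict morphisms are computed vertexwise. A free module defines a system, with $P_v$ spanned by the basis elements of height $\geq v$. This embeds $\mathbf{ab}(T)$ as a full subcategory of projective objects. The cokernels of controlled matrices are the *finitely presented* systems, and they are the finitely presented $\mathbf{ab}(T)$-modules of [Mu]. See [FTW], [ACMQ] and [BQ].

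Let $X$ be a manifold whose space of ends is identified with $\mathfrak F$ by a proper map $X\to T$. The homology groups of the preimages of the subtrees above the vertices form the *proper homology module* $\mathcal H_kX$. It is the homology of a complex of free modules, so it is finitely presented by the following result.

**Theorem 1.1.1** ([ACMQ, 3.2], see [Mu, §1.2]). *The kernel of a morphism between free modules is free. In particular a direct summand of a free module is free.*

The next proposition is proved in Appendix A.

**Proposition 1.1.2.** *Let $\lambda\colon P\to P^*$ be an alternating form which is an isomorphism in $\mathbf{ab}(T)$. After a controlled change of basis, the basis of $P$ is symplectic.*

## 1.2. The group of linking forms

For a system $A$ let
$$\partial_A\colon\prod_{v\neq o}A_v\to\prod_vA_v,\qquad(\partial_Ay)_v=y_v-\sum_{u\in v^+}y_u,\qquad y_o=0.$$
For a system of spaces $X$ we define $H^{lf}_*X$ as the homology of the mapping cone of the same map on singular chains. We use reduced chains for pointed spaces, which affects only degrees $\leq1$. Thus a $k$-cycle is a family of $k$-chains $m_v$ and $(k-1)$-cycles $n_v$ in $X_v$ such that $n_o=0$ and $m_v$ has boundary $n_v-\sum_{u\in v^+}n_u$. There is an exact sequence
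$$0\to\operatorname{Coker}\partial_{H_kX}\to H_k^{lf}X\to\operatorname{Ker}\partial_{H_{k-1}X}\to0.\tag{1.2.1}$$

Let $K(H)$ be the standard model of $K(H,2)$ as a topological abelian group. It is an additive functor of the abelian group $H$. Recall that $H_3K(H)=0$ and that $H_4K(H)$ is Whitehead's group $\Gamma H$. We put $R(H)=H_5K(H)$.

**Definition 1.2.2.** The group of *linking forms* on a system $A$ is
$$Q(A)=H_5^{lf}K(A).$$
By (1.2.1) a form $b$ determines elements $q_v\in\Gamma A_v$. Its *signature* $\sigma_b(v)$ is the signature of the image of $q_v$ in $\Gamma(A_o\otimes\mathbb Q)$, regarded as a symmetric tensor.

The complex defining $Q(A)$ is the cone of the map from the homotopy limit of the tower $n\mapsto\bigoplus_{|v|=n}\tilde C_*K(A_v)$ to its $0$th term. Hence $Q$ is functorial for all morphisms of systems, strict or not.

**Lemma 1.2.3.** *For a free module $P$ the group $H_k^{lf}K(P)$ vanishes for $k=0,1,3,5$. It is $\operatorname{Hom}_{\mathbb Z}(P^*,\mathbb Z)$ for $k=2$ and $\operatorname{Sym}(P)$ for $k=4$.*

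*Proof.* If $A_v=\bigoplus_{u\geq v}A^u$, then $\partial_A$ is injective and summation identifies its cokernel with $\prod_uA^u$. This applies to $P$. It also applies to the system $\Gamma P_v$, which is the module $\Gamma_TP$ of [Mu, §2.2]. Indeed $\Gamma P_v$ consists of the symmetric tensors, and we grade a pair of basis elements by the highest vertex lying below both heights. A matrix is controlled exactly when it has finitely many non-zero entries in each grade. The odd homology of $K(P_v)$ vanishes, so (1.2.1) gives the result. ∎

Let $F\xleftarrow{p}L\xrightarrow{p'}F'$ be a diagram of free modules with push-out $A$. We may make it strict by lowering the heights in $L$. The double mapping cylinders of $K(F_v)\leftarrow K(L_v)\to K(F'_v)$ map to $K(A_v)$. We compute their $H_5^{lf}$ by the Mayer–Vietoris sequence and Lemma 1.2.3, and obtain a homomorphism
$$\kappa\colon\{q\in\operatorname{Sym}(L)\;;\;pqp^*=0,\ p'qp'^*=0\}\to Q(A)$$
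which is natural in the diagram.

Given a presentation $d\colon G\to F$ of $A$, let $Z(d)$ be the group of pairs of controlled matrices $\beta\colon G^*\to F$ and $\epsilon\in\operatorname{Sym}(G)$ with
$$d\epsilon d^*+d\beta^*+\beta d^*=0.$$
Using the diagram $F\xleftarrow{(d,1)}G\oplus F\xrightarrow{(0,1)}F$ we define
$$[\beta,\epsilon]=\kappa\begin{pmatrix}\epsilon&\beta^*\\ \beta&0\end{pmatrix}\in Q(A).$$

**Proposition 1.2.4.** *The homomorphism $Z(d)\to Q(A)$ is onto. If $i\colon P\to G$ is the kernel of $d$, then its kernel consists of the pairs*
$$(dk+\psi i^*,\ iei^*-k-k^*),$$
*where $k\colon G^*\to G$ and $\psi\colon P^*\to F$ are controlled and $e\in\operatorname{Sym}(P)$.*

*Proof.* We may assume that $d$ is strict and $A_v=F_v/dG_v$. Let $C_\bullet$ be the simplicial system associated with $P\to G\to F$. Its terms are free by Theorem 1.1.1, and $K(C_\bullet)$ has realization equivalent to $K(A)$. We get a first quadrant spectral sequence
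$$E^2_{pq}=\pi_pH_q^{lf}K(C_\bullet)\Rightarrow H^{lf}_{p+q}K(A).$$
By Lemma 1.2.3 the only non-zero rows with $q\leq5$ are $q=2$ and $q=4$. The first one comes from an additive functor, so it vanishes for $p>2$. Therefore $Q(A)=\pi_1\operatorname{Sym}(C_\bullet)$. The isomorphism is induced by the inclusion of the 1-skeleton, that is, by $\kappa$.

The normalized 1-cycles form $Z(d)$. The faces of $(y,g,g',x)\in C_2=P\oplus G\oplus G\oplus F$ are $(g+iy,x+dg')$, $(g+g',x)$ and $(g',x)$. Their alternating sum on $\operatorname{Sym}(C_2)$ gives the stated boundaries. ∎

We regard $C=(d\colon G\to F)$ and $C^*=(d^*\colon F^*\to G^*)$ as complexes in degrees 3 and 2. A pair in $Z(d)$ defines a chain map
$$\varphi\colon C^*\to C,\qquad\varphi_2=\beta,\quad\varphi_3=-\beta^*-\epsilon d^*.$$
A controlled chain map $f$ between presentations sends $[\beta,\epsilon]$ to $[f_2\beta f_3^*,f_3\epsilon f_3^*]$, and $\varphi$ to $f\varphi f^*$.

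## 1.3. Nonsingular triples and formations

**Definition 1.3.1.** A *triple* $(A,w,b)$ consists of a finitely presented system $A$, a homomorphism $w\colon A_o\to\mathbb Z/2$ and a form $b\in Q(A)$. It is *nonsingular* if $b=[\beta,\epsilon]$ for some presentation $d$ and some pair such that

- (N1) $\beta$ induces an isomorphism $\operatorname{Coker}d^*\cong A$,
- (N2) $w(\beta x)\equiv\epsilon(x,x)\pmod2$ for all $x\in G^*$.

A vertex $v$ is *spin* if $w$ vanishes on the image of $A_u$ for almost all $u\geq v$.

The map induced by $\varphi$ on $H_3$ is, up to sign, the dual of the map on $H_2$. So (N1) holds if and only if $\varphi$ is a chain equivalence in $\mathbf{ab}(T)$.

**Definition 1.3.2.** Let $\lambda\colon L\to L^*$ be a symmetric isomorphism of free modules. A *Lagrangian quotient* is a morphism $p\colon L\to F$ to a free module such that
$$0\to F^*\xrightarrow{\lambda^{-1}p^*}L\xrightarrow{p}F\to0$$
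is exact. A *formation* consists of $(L,\lambda)$ and two Lagrangian quotients $p\colon L\to F$ and $p'\colon L\to F'$. Its triple consists of the push-out $A$, the homomorphism $w$ induced by $x\mapsto\lambda(x,x)\bmod2$, and $b=\kappa(\lambda^{-1})$.

**Lemma 1.3.3.** *A triple is nonsingular if and only if it is the triple of a formation.*

*Proof.* Given a formation, put $G=\operatorname{Ker}p'$, identify $F'$ with $G^*$ by means of $\lambda$, and split $p'$. Then
$$L=G\oplus G^*,\qquad\lambda^{-1}=\begin{pmatrix}\epsilon&1\\1&0\end{pmatrix},\qquad p=(d,\beta),\qquad p'=(0,1),$$
with $(\beta,\epsilon)\in Z(d)$. Conversely any pair in $Z(d)$ defines such data, and $p'$ is a Lagrangian quotient. The sequence for $p$ is the mapping cone of $\varphi$, so it is exact if and only if (N1) holds.

The push-out is $\operatorname{Coker}d$, and $w$ is given by (N2). Finally, the maps $1$, $1\oplus\beta$ and $\beta$ form a morphism from $F\leftarrow L\to G^*$ to $F\leftarrow G\oplus F\to F$. Hence $\kappa(\lambda^{-1})=[\beta,\epsilon]$. ∎

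A *block formation* is given by unimodular lattices $(D_v,\lambda_v)$ of finite rank, with $D_o=0$, and Lagrangian quotients
$$p_v\colon D_v\oplus\bigoplus_{u\in v^+}D_u\to J_v.$$
Here $L$ is the orthogonal sum of all the $D_v$, while $F$ and $F'$ are the sums of the $J_v$ with $|v|$ even and odd, respectively. We place $J_v$ at height $v$ and $D_v$ at the parent of $v$.

Choose cycles $n_v$ in $K(D_v)$ representing $(-1)^{|v|}\lambda_v^{-1}$, and chains $m_v$ in $K(J_v)$ with boundary the image of $n_v-\sum_{u\in v^+}n_u$. They form a cycle in the double mapping cylinder whose Mayer–Vietoris boundary is $\lambda^{-1}$. Thus *any such family $(m_v,n_v)$ represents $b$.*

The next lemma is an algebraic form of an argument of Novikov [No].

**Lemma 1.3.4.** *For a block formation, $\sigma_b(v)=(-1)^{|v|}\operatorname{sign}D_v$.*

*Proof.* Let $I$ be the kernel of $D_v\to A_o$. Since $q_v$ is the image of $(-1)^{|v|}\lambda_v^{-1}$, we have $\sigma_b(v)=(-1)^{|v|}\operatorname{sign}I^\perp$. It is therefore enough to show that $I$ has signature zero.

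Write $L=L^-\oplus D_v\oplus L^+$ with $L^+=\bigoplus_{u>v}D_u$. One of the two Lagrangians is a sum of subgroups $G_1\subset L^-$ and $G_2\subset D_v\oplus L^+$. The other is a sum of $G_3\subset L^-\oplus D_v$ and $G_4\subset L^+$. Hence $I$ is the sum of $D_v\cap(G_1+G_3)$ and $D_v\cap(G_2+G_4)$.

If $x=g_1+g_3$ lies in the first of these, then $0=\lambda(x-g_1,x-g_1)=\lambda(x,x)$. The same holds for the second. A form spanned by two isotropic subgroups has signature zero. ∎

**Lemma 1.3.5.** *Every formation is isomorphic to a block formation in which $D_v$ is odd for all non-spin vertices $v\neq o$.*

*Proof.* Split $L=F\oplus F^*$, with $F^*=\operatorname{Ker}p$, and enumerate the basis $f_j$ of $F$. The substitution
$$f_j\mapsto f_j-\sum_{i<j}\lambda(f_i,f_j)f_i^*\tag{1.3.6}$$
is controlled and makes $L$ an orthogonal sum of planes $\langle f_j,f_j^*\rangle$. We call them the planes of family 0. In the same way $p'$ gives the planes of family 1. We may assume that no plane has height $o$.

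We choose inductively sublattices $\Lambda_v$, spanned by almost all of the planes of family $|v|\bmod2$ and height $\geq v$, such that $\Lambda_u\subset\Lambda_v$ for $u\in v^+$. This is possible because the passage from one family to the other is controlled. For $|v|\leq1$ we take all such planes. If $v\neq o$ is not spin, then $\Lambda_v$ contains a vector of odd square, and we choose the $\Lambda_u$, $u\in v^+$, orthogonal to it.

Let $D_v$ be the orthogonal complement of $\bigoplus_{u\in v^+}\Lambda_u$ in $\Lambda_v$. It is unimodular of finite rank, it is odd when required, and $D_o=0$. The lattice $D_v\oplus\bigoplus_{u\in v^+}D_u$ is the complement in $\Lambda_v$ of the $\Lambda_t$ for the grandchildren $t$ of $v$. So it is a finite sum of planes of family $|v|\bmod2$, and each plane occurs in exactly one such sum.

Hence $p$ and $p'$ split into blocks $p_v$. The map $\bigoplus D_v\to L$ is a controlled bijective isometry. Its inverse is its adjoint, which is also controlled. ∎

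# Chapter 2. The invariants of an open 5-manifold

In this chapter we cut a manifold into compact pieces, read off its invariants, and realize all possible values. Manifolds are oriented, and either smooth or topological. In the topological case we use general position, transversality, handle decompositions and surgery as provided by [KS] and [FQ].

## 2.1. Decompositions along a tree

**Definition 2.1.1.** A *5-manifold over $T$* is a properly 1-connected open 5-manifold $M$ together with a homeomorphism of its space of ends with $\mathfrak F$. Diffeomorphisms, homeomorphisms and proper homotopy equivalences *over $T$* preserve the orientation and this identification.

A *decomposition* expresses $M$ as a locally finite union of compact submanifolds $M_v$, possibly disconnected, glued along closed hypersurfaces $N_v$, $v\neq o$, with
$$\partial M_v=N_v\sqcup\bigsqcup_{u\in v^+}-N_u,\qquad N_o=\emptyset.$$
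We require that all components of the $M_v$ and $N_v$ are simply connected, and that $E_v=\bigcup_{u\geq v}M_u$ has set of ends $\mathfrak F_v$. The decomposition is *full* if all maps $H_2\partial M_v\to H_2M_v$ are onto.

Given a decomposition, $\mathcal H_2M$ is the system $A_v=H_2E_v$. We can always push a decomposition outwards, replacing $E_v$ by the union of the $E_u$ with $u\geq v$ and $|u|=m(|v|)$. In this way any morphism with source $\mathcal H_2M$ becomes strict.

**Lemma 2.1.2.** *Every 5-manifold over $T$ has a full decomposition.*

*Proof.* Given a compact set $C$, take $C'$ as in the definition of proper 1-connectedness, and a compact connected 5-dimensional submanifold $X$ with $C'$ in its interior. Circles representing generators of the fundamental groups of $\partial X$ bound disjoint embedded discs in $M-C$, transverse to $\partial X$.

As in [Br], we exchange a neighbourhood of an innermost subdisc between $X$ and its complement. This is a surgery on a circle in the 4-manifold $\partial X$, so it replaces the fundamental group by its quotient by that circle. After finitely many steps all components of $\partial X$ are simply connected. We add to $X$ the compact components of its complement.

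We obtain in this way an exhaustion $X_1\subset X_2\subset\cdots$. The pieces cut out by the $\partial X_n$ are simply connected, since their fundamental groups are free factors of $\pi_1M$. After passing to a subsequence, the ends of each component of $M-X_n$ lie in a single $\mathfrak F_v$ with $|v|=n$. Grouping the components accordingly gives a decomposition.

Finally, choose disjoint embedded 2-spheres generating $H_2M_v$ and join them to $\partial M_v$ by arcs. Transfer regular neighbourhoods of the spheres and arcs to the adjacent pieces. The second homology of what is left is generated by parallel copies and meridians of the spheres, and these lie in the boundary. A receiving piece changes by boundary connected sum with $D^3$-bundles over $S^2$, which preserves fullness. ∎

## 2.2. The linking form of a manifold

Choose maps $N_v\to K(A_v)$ inducing the natural maps on $H_2$, and extend them to such maps $M_v\to K(A_v)$. Together they give compatible maps $c_v\colon E_v\to K(A_v)$. Since $H^1(\partial M_v;A_v)=0$, two compatible families inducing the same maps on $H_2$ are homotopic through compatible families.

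The fundamental chains of the $M_v$ and $N_v$ therefore define an element
$$b_M=c_*[M]\in Q(\mathcal H_2M),$$
the *controlled linking form* of $M$. We regard $w_2(M)$ as a homomorphism $w_M\colon H_2M\to\mathbb Z/2$.

We also put $s_M(v)=\operatorname{ks}(N_v)\in\mathbb Z/2$. This is the value of the Kirby–Siebenmann class of $M$ on $[N_v]$. The classes $[N_v]$ do not depend on the decomposition and they generate $H_4(M;\mathbb Z/2)$. So, by [KS], $M$ is smoothable if and only if $s_M=0$.

**Definition 2.2.1.** A function $s$ from the vertices to $\mathbb Z/2$ is *admissible* for a triple if $s(o)=0$, $s(v)=\sum_{u\in v^+}s(u)$ for all $v$, and
$$\sigma_b(v)\equiv8s(v)\pmod{16}\quad\text{for every spin vertex }v.$$

**Proposition 2.2.2.** *The triple $(\mathcal H_2M,w_M,b_M)$ is invariant under proper homotopy equivalences over $T$. It is nonsingular, $\sigma_{b_M}(v)=\operatorname{sign}N_v$, and $s_M$ is admissible.*

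*Proof.* Let $f\colon M\to M'$ be such an equivalence. We may assume that $f(E_v)\subset E'_v$. The families $c'_vf$ and $K(f_*)c_v$ agree on $H_2$, so they are homotopic, and $f_*b_M=b_{M'}$. The class $w_2$ is determined by Wu's formula $Sq^2x=w_2x$ on $H_c^3(M;\mathbb Z/2)$. Taking $f$ to be the identity shows that the triple does not depend on the decomposition.

Now take a full decomposition. Then $H^3M_v\cong H_2(M_v,\partial M_v)=0$, so $H_2M_v$ is free and $H_3M_v$ is finite. The latter group embeds in $H_3(M_v,\partial M_v)\cong(H_2M_v)^*$, so it vanishes. We get an exact sequence
$$0\to(H_2M_v)^*\to H_2\partial M_v\to H_2M_v\to0.$$
Thus $J_v=H_2M_v$ and $D_v=H_2N_v$, with $(-1)^{|v|}$ times the intersection form, define a block formation. Its push-out is $\mathcal H_2M$ by the Mayer–Vietoris sequence. Its homomorphism $w$ is $w_M$ by Wu's formula in the $N_v$.

The maps $c_v$ can be chosen to factor through $K(D_v)$ on $N_v$ and through $K(J_v)$ on $M_v$. The fundamental class of a simply connected 4-manifold maps to the inverse of its intersection form. So the fundamental chains give a family $(m_v,n_v)$ as in Section 1.3, and the linking form of the formation is $b_M$.

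Lemmas 1.3.3 and 1.3.4 give nonsingularity and the formula for $\sigma$. The signature and ks are cobordism invariants. If $v$ is spin, then $N_v$ is cobordant to a union of spin manifolds $N_u$, for which $\operatorname{sign}\equiv8\operatorname{ks}\pmod{16}$. Hence $s_M$ is admissible. ∎

## 2.3. Realization of the invariants

We use Freedman's theorem in the following form [FQ, 10.1]. Let $D$ be a unimodular lattice and $s\in\mathbb Z/2$, and assume $\operatorname{sign}D\equiv8s\pmod{16}$ if $D$ is even. Then there is a closed simply connected topological 4-manifold with form $D$ and Kirby–Siebenmann invariant $s$. Every isometry between the forms of two such manifolds with the same invariant is induced by a homeomorphism.

**Theorem 2.3.1.** *Every nonsingular triple, together with any admissible function $s$, is realized by a topological 5-manifold over $T$.*

*Proof.* Take a block formation as in Lemma 1.3.5. If $D_v$ is even, with $v\neq o$, then $v$ is spin. So by Lemma 1.3.4 there are closed simply connected 4-manifolds $N_v$ with form $(-1)^{|v|}\lambda_v$ and $\operatorname{ks}(N_v)=s(v)$.

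Consider the connected sum of $N_v$ and the $-N_u$, $u\in v^+$. It has $\operatorname{ks}=0$. Its form is a sum of planes $\langle f_j,f_j^*\rangle$, where the $f_j^*$ span $\operatorname{Ker}p_v$. Such a plane is the form of the boundary of a $D^3$-bundle over $S^2$, with $f_j^*$ the class of the fibre.

By Freedman's theorem the connected sum therefore bounds a boundary connected sum of such bundles, in such a way that the inclusion induces $p_v$. Attaching 4-handles along the separating 3-spheres gives a simply connected $M_v$ with boundary $N_v\sqcup\bigsqcup-N_u$ and the same $H_2$.

The union of the $M_v$ is a 5-manifold over $T$ with a full decomposition, and its block formation is the given one. ∎

# Chapter 3. Proper cobordisms

Here we prove that the invariants are complete. We compute two bordism groups, assemble a cobordism from compact pieces, and turn it into a product.

## 3.1. Two bordism groups

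Let $\mathbf B$ be $BSO$ or $BSTop$, and represent $w_2$ by a fibration $\mathbf B\to K(\mathbb Z/2)$. Given an abelian group $H$ and $w\colon H\to\mathbb Z/2$, let $B(H)$ be the pull-back along $K(w)$. Thus a $B(H)$-structure consists of a classifying map $\nu$ for the stable normal bundle and a map $f$ to $K(H)$ with $wf=w_2\nu$. We denote the bordism groups by $\Omega_*(H,w)$.

The Bockstein identifies $H_3(K(H);\mathbb Z/2)$ with $H[2]=\{x\,;\,2x=0\}$. Let
$$\omega\colon R(H)\to H[2]$$
be reduction mod 2 followed by the dual of $Sq^2+w$.

The group $R(\mathbb Z/2)=\mathbb Z/2$ is generated by the Wu manifold $SU(3)/SO(3)$. Both $\iota Sq^1\iota$ and $Sq^2Sq^1\iota$ are non-zero on this generator, where $\iota$ is the fundamental class of $K(\mathbb Z/2)$. For $x\in H[2]$ let $r(x)\in R(H)$ be the image of the generator under $x\colon\mathbb Z/2\to H$. Naturality with respect to $(H,w)\to(\mathbb Z/2,1)$ and $(\mathbb Z/2,0)\to(H,w)$ gives
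$$w\omega=0,\qquad\omega r(x)=x\quad\text{if }w(x)=0.\tag{3.1.1}$$

**Proposition 3.1.2.** *An element of $\Omega_4(H,w)$ is determined by its signature, its Kirby–Siebenmann invariant and its fundamental class in $\Gamma H$. The fundamental class gives an isomorphism $\Omega_5(H,w)\cong\operatorname{Ker}\omega$.*

*Proof.* We may assume that $H$ is finitely generated. We use the spectral sequence of [Te],
$$E^2_{pq}=H_p(K(H);\Omega_q^{Spin})\Rightarrow\Omega_{p+q}(H,w).$$
The differential $d_2$ is the dual of $Sq^2+w$ on the row $q=1$, and the same preceded by reduction mod 2 on the row $q=0$. In both categories the coefficients are $\mathbb Z,\mathbb Z/2,\mathbb Z/2,0,\mathbb Z,0$ for $q=0,\dots,5$. The term $E_{0,4}$ is detected by the signature, so no differential hits it.

By [Se] the mod 2 cohomology of $K(H)$ is polynomial. Its generators of degree $\leq5$ are classes $x_i$ of degree 2, classes $y_j$ of degree 3, and the $Sq^2y_j$. Hence $Sq^2+w$ is injective on $H^3$, and $E^3_{3,2}=0$.

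Next we show that $E^3_{4,1}=0$. If $H$ is free we can arrange that $w$ is $0$ or $x_1$. The cohomology ring with differential $Sq^2+w$ is then a tensor product of complexes $\mathbb F_2[x]$ with differentials $x^n\mapsto nx^{n+1}$ or $x^n\mapsto(n+1)x^{n+1}$. So it is exact in positive degrees, and $E^3_{4,1}=0$. In general, choose a map from a free group to $H$ which is an isomorphism mod 2. It induces isomorphisms on $E^2_{4,1}$ and $E^2_{2,2}$, hence a surjection on $E^3_{4,1}$. It follows that $\Omega_5(H,w)$ embeds in $\operatorname{Ker}\omega$.

Now compare with $(\mathbb Z/2,1)$, whose bordism groups are the oriented ones. The dual of $E^3_{2,2}$ is $\{x\,;\,x^2=wx\}=\{0,w\}$. By (3.1.1), $E^3_{3,1}=H[2]/(H[2]\cap\operatorname{Ker}w)$. Both groups thus embed in the corresponding terms for $(\mathbb Z/2,1)$. Those terms survive, because $E_{5,0}$ is there generated by the Wu manifold.

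Therefore no further differential leaves $\operatorname{Ker}\omega$, and the kernel of $\Omega_4(H,w)\to\Gamma H$ embeds in the oriented bordism group. The latter is detected by the signature and ks. ∎

The function $r$ is not additive. The following lemma realizes its deviation from additivity geometrically.

**Lemma 3.1.3.** *Let $X$ be a compact 5-manifold, $g\colon X\to K(H)$ a map, and $z\colon X\to K(\mathbb Z/2)$ a map vanishing near $\partial X$. Let $a\in H_2X$ be the Bockstein of $z\cap[X]$, and assume that $\langle z,a\rangle=0$. Given $x\in H[2]$, map the double $DX$ to $K(H)$ by $g+xz$ on one half and by $g$ on the other. Its class in $R(H)$ is*
$$r(g_*a+x)-r(g_*a)-r(x).$$

*Proof.* By the Künneth formula,
$$R(H\oplus\mathbb Z/2)=R(H)\oplus R(\mathbb Z/2)\oplus H[2].$$
The last coordinate is the cap product with $\iota$, followed by projection to $H_3(K(H);\mathbb Z/2)$.

Map $DX$ to $K(H\oplus\mathbb Z/2)$ by $(g,z)$ and $(g,0)$. The first coordinate of its class is zero, since the map to $K(H)$ factors through $X$. The second is $\langle zSq^1z,[X]\rangle=\langle z,a\rangle=0$. The third is $g_*a$.

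The element $r(g_*a,1)-r(g_*a,0)-r(0,1)$ has the same three coordinates. Now apply $(1,x)\colon H\oplus\mathbb Z/2\to H$. ∎

## 3.2. Construction of a cobordism

**Proposition 3.2.1.** *Let $M$ and $M'$ be 5-manifolds over $T$, both smooth or both topological, with isomorphic triples and $s_M=s_{M'}$. Let $(A,w,b)$ be the triple of $M$. Then there are a properly 1-connected cobordism $W$ between them, with the same space of ends, and a morphism $\rho\colon\mathcal H_2W\to A$ such that $w_2(W)=w\rho$ and $\rho$ restricts to isomorphisms on $\mathcal H_2M$ and $\mathcal H_2M'$.*

*Proof.* **Step 1: the obstruction.** Take $A_v=H_2E_v$, and decompose $M'$ so that the isomorphism $\mathcal H_2M'\to A$ is strict. The pieces of both manifolds get compatible $B(A_v)$-structures.

By Propositions 2.2.2 and 3.1.2 there are $B(A_v)$-bordisms $V_v$ between $N_v$ and $N'_v$. The manifolds $M_v$, $-M'_v$, $V_v$ and $-V_u$, $u\in v^+$, fit together to form a closed $B(A_v)$-manifold $Y_v$. Let $y_v\in R(A_v)$ be its class.

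In (1.2.1) the family $(y_v)$ represents the difference of the two linking forms, which is zero. Therefore
$$y_v=t_v-\sum_{u\in v^+}t_u$$
for some $t_v\in R(A_v)$ with $t_o=0$. Put $x_v=\omega(t_v)\in A_v[2]$. Since $\omega(y_v)=0$, we have
$$x_v=\sum_{u\in v^+}x_u,\qquad w(x_v)=0.\tag{a}$$
By (3.1.1) and Proposition 3.1.2, $t_v-r(x_v)$ is the class of a closed $B(A_v)$-manifold. Subtracting these manifolds from the $V_v$ we arrange that
$$y_v=r(x_v)-\sum_{u\in v^+}r(x_u).\tag{b}$$

**Step 2: changing the map on $M$.** For each vertex $v$, with children $u_1,\dots,u_m$, consider the pairs
$$(x_{u_1}+\dots+x_{u_{l-1}},\ x_{u_l})\in A_v[2]\times A_v[2],\qquad2\leq l\leq m.$$
List all these pairs as $(a_j,a'_j)$, $j=1,2,\dots$, with vertices $v(j)$ of non-decreasing level. By (a) and (b),
$$y_v=\sum_{v(j)=v}\bigl(r(a_j+a'_j)-r(a_j)-r(a'_j)\bigr).\tag{c}$$

The class $a_j$ is the Bockstein of an element of $H_3(E_{v(j)};\mathbb Z/2)$. Represent the Poincaré dual of this element by a map $z_j\colon M\to K(\mathbb Z/2)$ supported in the interior of a compact submanifold $X_j\subset\operatorname{int}E_{v(j)}$. The family of the $X_j$ is locally finite. By (a), each $x_u$ is represented in $M$ by cycles outside any given compact set. Hence
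$$\langle z_i,a_j\rangle=\langle z_i,a'_j\rangle=0\quad\text{for all }i,j.\tag{d}$$

On $M\times[0,1]$ consider the map which at time $t$ is
$$c_o+\sum_{2^{-j}<t}a'_jz_j.$$
It is continuous away from the locally finite family of slits $X_j\times\{2^{-j}\}$. Since $w(a'_j)=0$, it defines a $B(A_o)$-structure. Open each slit to a hole with boundary $DX_j$, and call the resulting manifold $Z$.

Just below the $j$th slit the map is $g_j=c_o+\sum_{i>j}a'_iz_i$. For $i>j$ either $v(i)\geq v(j)$ or $X_i$ misses $E_{v(j)}$. So on $E_{v(j)}$ the same formula, with $c_{v(j)}$ in place of $c_o$, lifts $g_j$ to $K(A_{v(j)})$. By (d) this lift sends $a_j$ to $a_j$. Lemma 3.1.3, equation (c) and Proposition 3.1.2 now show that $Y_v$ is $B(A_v)$-bordant to $\bigsqcup_{v(j)=v}DX_j$. The orientations of the doubles do not matter, since their classes have order at most 2.

On $M\times\{0\}$ we have the original structure. On $M\times\{1\}$ the structure induces the endomorphism $1+\phi$ of $A$. Here $\phi$ is represented by the maps
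$$A_u\to A_v,\qquad a\mapsto\sum_{v(j)\geq v}\langle z_j,a\rangle a'_j,$$
for $u$ so far above $v$ that $E_u$ misses the $X_j$ with $v(j)<v$. By (d), $\phi^2=0$. Thus $1+\phi$ is an automorphism.

**Step 3: assembly.** Glue the bordisms from the $Y_v$ to the doubles along the $V_v$. The boundary of the result consists of $M$, $-M'$ and the $DX_j$. Attach $Z$ along $M\times\{0\}$ and the $DX_j$. We obtain a $B(A_o)$-cobordism $W$ from $M\times\{1\}$ to $M'$.

The part of $Z$ over $E_v$, together with the bordisms indexed by $u\geq v$, is a subset of $W$ with compact frontier. On this subset the structure lifts to $B(A_v)$ outside a compact set, and the lifts for different vertices are compatible outside compact sets. Cutting sufficiently far out, we can therefore write $W$ as a union of compact $B(A_v)$-manifolds $W_v$, glued along $B(A_v)$-hypersurfaces in the pattern of $T$.

We make each hypersurface connected by surgeries on 0-spheres, inserting into $W$ the trace of the surgeries followed by its reverse. Since $B(A_v)$ is simply connected, we can then make each $W_v$ connected and simply connected by interior surgeries [Kr, §3]. Now $W$ has space of ends $\mathfrak F$, and it is properly 1-connected by van Kampen's theorem. The maps to the $K(A_v)$ induce $\rho$. ∎

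**Remark 3.2.2.** Step 2 is empty when $T$ is a ray. The simplest case where (b) is non-zero is that of three classes of order 2 which come from three different ends and add up to zero. This is the configuration $\underline V^{(3,5)}$ which carries the non-trivial chain cup-product in [Mu, §4.1].

## 3.3. Surgery on the cobordism

We use the following known result.

**Theorem 3.3.1.** *Let $W$ be a smooth or topological cobordism of dimension $\geq6$ between $M$ and $M'$, all three properly 1-connected. Suppose that both inclusions induce homeomorphisms on ends and isomorphisms on proper homology modules. Then $W\cong M\times[0,1]$ relative to $M$.*

Indeed the inclusions are proper homotopy equivalences by the proper Whitehead theorem [FTW], [BQ, VI.6]. The proper $s$-cobordism theorem [Si] then applies, since its obstruction group vanishes in the properly 1-connected case.

**Proposition 3.3.2.** *Under the hypotheses of Proposition 3.2.1, the manifolds $M$ and $M'$ are diffeomorphic, respectively homeomorphic, over $T$.*

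*Proof.* The kernel of $\rho$ is a direct summand of $\mathcal H_2W$, so it is the image of a free module. By the Hurewicz theorem and general position we can represent the basis of this module by a locally finite family of disjoint embedded 2-spheres. Their normal bundles are trivial because $w_2(W)=w\rho$. Surgery on them does not affect the ends or proper 1-connectedness, and it replaces $\mathcal H_2W$ by $\mathcal H_2W/\operatorname{Ker}\rho$. We may thus assume that both inclusions are isomorphisms on $\mathcal H_k$ for $k\leq2$.

A locally finite handle decomposition gives a bounded complex of free modules computing $\mathcal H_*(W,M)$, whose dual computes $\mathcal H_{6-*}(W,M')$. Both relative homologies vanish in degrees $\leq2$. So the complex is equivalent to a projective module $P=\mathcal H_3(W,M)$ concentrated in degree 3, and $\mathcal H_3(W,M')=P^*$. By Theorem 1.1.1, $P$ is free.

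The morphism $\mathcal H_3W\to P$ is onto, since $\mathcal H_2M\to\mathcal H_2W$ is injective. Choose a section $j$. The composite
$$\lambda\colon P\xrightarrow{j}\mathcal H_3W\to\mathcal H_3(W,M')=P^*$$
is the intersection form on $jP$, so it is alternating. The second arrow is onto, and $\mathcal H_3W$ is the sum of $jP$ and the image of $\mathcal H_3M$. Classes coming from the boundary have zero intersection with $jP$, so they map to zero in $P^*$. Hence $\lambda$ is a split epimorphism. Since $\lambda^*=-\lambda$, it is an isomorphism.

By Proposition 1.1.2 we may assume that the basis of $P$ is symplectic. The proper Hurewicz morphism is onto in degree 3, see [Mu, §1.3]. So $j$ is represented by a locally finite family of 3-spheres, which we put in general position. The Whitney circles needed to remove the excess intersections and self-intersections form a locally finite family. As $W$ is properly 1-connected, they bound a locally finite family of Whitney discs, which in dimension 6 can be taken embedded and disjoint. After the Whitney moves the spheres are embedded, each symplectic pair meets in one point, and there are no other intersections.

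As in [Wa] and [Ju], each pair has a neighbourhood which is a punctured $S^3\times S^3$. Replace all these neighbourhoods by discs. This kills $P$ and $P^*$ and does not change the other relative homology modules. Theorem 3.3.1 applies to the resulting cobordism. ∎

# Chapter 4. The classification theorems

This chapter contains the main results. We state the general theorem, translate it into ordinary algebra for one end, and work out two families of examples.

## 4.1. Manifolds with arbitrary ends

**Theorem 4.1.1.** *Let $T$ be any tree as in Section 1.1.*

1. *The assignment $M\mapsto(\mathcal H_2M,w_M,b_M)$ is a bijection from the diffeomorphism classes of smooth 5-manifolds over $T$ to the isomorphism classes of nonsingular triples with $\sigma_b(v)\equiv0\pmod{16}$ at every spin vertex.*
2. *The assignment $M\mapsto(\mathcal H_2M,w_M,b_M,s_M)$ is a bijection from the homeomorphism classes of topological 5-manifolds over $T$ to the isomorphism classes of nonsingular triples equipped with an admissible function.*

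*Proof.* The maps are well defined by Proposition 2.2.2 and injective by Proposition 3.3.2. They are onto by Theorem 2.3.1, since a manifold with $s_M=0$ is smoothable. ∎

**Corollary 4.1.2.** *Two smooth properly 1-connected open 5-manifolds are diffeomorphic if and only if they have the same proper homotopy type. In particular a topological manifold of this kind has at most one smooth structure up to diffeomorphism.*

*Proof.* Use a proper homotopy equivalence to transport the orientation and the identification of the ends. Then apply Proposition 2.2.2 and the theorem. ∎

**Remark 4.1.3.** Every finitely presented module $\operatorname{Coker}d$ is a direct summand of $\mathcal H_2M$ for some smooth spin $M$. Indeed the presentation $\left(\begin{smallmatrix}0&d\\-d^*&0\end{smallmatrix}\right)$ carries the nonsingular form $b=[1,0]$. The automorphism $1\oplus-1$ sends $b$ to $-b$, so $\sigma_b=0$. For more than four ends the module category has wild representation type, see [Mu, §6.1].

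## 4.2. Manifolds with one end

In this section $T$ is a ray, so a matrix is controlled exactly when its rows and columns are finite. We write $F^\vee=\operatorname{Hom}(F,\mathbb Z)$. For a complex $C=(d\colon G\to F)$ in degrees 3 and 2 we put $C^\vee=(F^\vee\to G^\vee)$, in the same degrees.

**Definition 4.2.1.** An *intersection complex* consists of a complex $C=(G\to F)$ of countable free abelian groups, a homomorphism $w\colon H_2C\to\mathbb Z/2$ and a homotopy class of chain maps $\Delta\colon C\to C^\vee$, subject to two conditions.

- (I1) There is a symmetric form $\eta$ on $F$ such that $\eta(x,x)\equiv w(x)\pmod2$ and $\Delta_2(x)(g)+\Delta_3(g)(x)=\eta(dg,x)$ for all $x\in F$, $g\in G$.
- (I2) The induced map $H_3(C;\mathbb F_p)\to H^2(C;\mathbb F_p)$ is injective for every prime $p$.

An *equivalence* is a chain homotopy equivalence preserving $w$ and $\Delta$.

Condition (I1) does not depend on the representative, since a homotopy $h$ changes $\eta$ by $h+h^*$.

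If $M$ has one end, its reduced chain complex is equivalent to such a $C$. Poincaré duality followed by forgetting supports gives
$$\Delta_M\colon C_*M\simeq C_c^{5-*}M\to C^{5-*}M.$$
This is the class in $H^5(M\times M;\mathbb Z)$ dual to the diagonal.

**Theorem 4.2.2.** *The assignment $M\mapsto(\tilde C_*M,w_M,\Delta_M)$ is a bijection from the oriented diffeomorphism classes of one-ended properly 1-connected open 5-manifolds to the equivalence classes of intersection complexes. The same holds for topological manifolds up to oriented homeomorphism.*

For $C=0$ this is Stallings' theorem in dimension 5.

In the proof we use *weak formations*. A weak formation is a countable free abelian group $L$ with any symmetric form $\lambda$ and two isotropic subgroups $G$, $G'$ with free quotients. It defines $w$ as before, and a map $\Delta$ as the composite
$$C=(G\to L/G')\xleftarrow{\ \simeq\ }(G\oplus G'\to L)\xrightarrow{\ \simeq\ }(G'\to L/G)\xrightarrow{\ \lambda\ }C^\vee.\tag{4.2.3}$$
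If we choose a splitting $L=F\oplus G'$, then $\Delta_2(x)(g)=\lambda(x,g)$ and $\Delta_3(g)(x)=\lambda(dg-g,x)$. So (I1) holds with $\eta=\lambda|_F$.

A formation is a weak formation, with $G=\operatorname{Ker}p'$ and $G'=\operatorname{Ker}p$. In this case the last arrow of (4.2.3) is an isomorphism onto $C^*\subset C^\vee$, so (I2) holds too. Moreover $\Delta\colon C\to C^*$ is a controlled equivalence. The splitting used in Lemma 1.3.3 shows that its homotopy inverse is $\varphi$. The following result is proved in Appendix B.

**Proposition 4.2.4.** *Two formations over a ray with equivalent intersection complexes have isomorphic triples.*

*Proof of Theorem 4.2.2.* For one end we always have $\sigma_b=0$ and $s=0$. In view of Theorem 4.1.1 and Proposition 4.2.4, two things remain to be proved.

First, $\Delta_M$ is the map (4.2.3) for the formation of a full decomposition. Let $U$ and $U'$ be the unions of the even and of the odd pieces, and $X=U\cap U'$. In degrees 2 and 3, the homology of $X$, $U$, $U'$ is $L$, $F$, $F'$, concentrated in degree 2. That of $(M,X)$, $(M,U)$, $(M,U')$ is $G\oplus G'$, $G$, $G'$, concentrated in degree 3. So, as for cellular chains, the first three complexes of (4.2.3) are models of $\tilde C_*M$, and the equivalences between them correspond to the identity.

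Cap product with $[M]$ carries the compactly supported cochains of $(M,U)$ to the chains of $U'$. On the subcomplex and the quotient it induces the duality isomorphisms $G^*\cong F'$ and $F^*\cong G'$ of the compact pieces, which are given by $\lambda$. This proves the claim, for a suitable fixed choice of sign conventions.

Second, every intersection complex comes from a formation. Start with $L=F\oplus G$ and
$$\lambda((x,g),(x',g'))=\eta(x,x')-\Delta_3(g)(x')-\Delta_3(g')(x).$$
The subgroups $\{(dg,g)\}$ and $0\oplus G$ are isotropic, by (I1) and because $\Delta$ is a chain map. They define a weak formation which realizes $(C,w,\Delta)$.

A weak formation can be enlarged as follows. Choose a basis of $L/G$, let $\Phi$ be the span of the dual basis, and add $\Phi$ to both $L$ and $G$. Extend $\lambda$ by the evaluation pairing between $\Phi$ and $L$, and by zero on $\Phi$. The inclusion is an equivalence of intersection complexes. Apply this construction alternately to $G$ and $G'$, infinitely often, and pass to the union. Both quotients remain free.

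In the union, modulo any prime $p$, every non-zero element of $L/G$ pairs non-trivially with $G$, and similarly for $G'$. So an element of $L\otimes\mathbb F_p$ orthogonal to everything lies in
$$(G\otimes\mathbb F_p)\cap(G'\otimes\mathbb F_p)=H_3(C;\mathbb F_p),$$
and it vanishes by (I2). Thus the pairing of $G$ with $L/G$ is nondegenerate on both sides modulo every prime, and so is that of $G'$ with $L/G'$.

Such a pairing has dual bases, by Mackey's argument [Ma]. A primitive vector on either side pairs to 1 with some vector on the other side, so this pair splits off. Alternating between the two sides exhausts both groups.

The substitution (1.3.6) now gives two decompositions of $L$ into orthogonal planes, adapted to $G$ and to $G'$. The change of basis is an isometry, and both it and its inverse have finite columns. Hence it also has finite rows, and we have a formation. ∎

## 4.3. Manifolds with the homology of a Moore space

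Here all manifolds are oriented, open, 5-dimensional, properly 1-connected and one-ended, and they are taken up to oriented diffeomorphism.

**Corollary 4.3.1.** *The manifolds with torsion $H_2$ correspond bijectively to the isomorphism classes of pairs $(H,\ell)$, where $H$ is a countable torsion abelian group and $\ell\colon H\otimes H\to\mathbb Q/\mathbb Z$ is a skew-symmetric form with zero radical.*

*Proof.* Since $H^2C=0$, condition (I2) forces $H_3C=0$. So $C$ is a free resolution of $H$. A chain map $\Delta$ is given by a rational form $\tilde\ell$ on $F$, with $\Delta_2(x)(g)=\tilde\ell(x,dg)$ and $\Delta_3(g)(x)=\tilde\ell(dg,x)$. Its homotopy class is the reduction $\ell$ of this form modulo $\mathbb Z$.

Condition (I1) says that $\ell$ is skew-symmetric and $\ell(x,x)=w(x)/2$. Condition (I2) says that the radical contains no element of prime order. ∎

**Corollary 4.3.2.** *Let $H$ be a countable torsion-free abelian group. The spin manifolds with $H_2\cong H$ and $H_3=0$ correspond bijectively to the orbit set*
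$$\operatorname{Ext}(\wedge^2H,\mathbb Z)/\operatorname{Aut}(H).$$

*Proof.* Again $C$ is a free resolution of $H$, and (I2) is vacuous. Since $w=0$ we can arrange that $\eta=0$. Then $\Delta$ is the same as a 1-cocycle on the free resolution
$$0\to\Gamma G\to G\otimes F\to\wedge^2F$$
of $\wedge^2H$. The coboundaries are the chain maps with an alternating null-homotopy.

If such a $\Delta$ has any null-homotopy $h$, then $h+h^*$ is an even symmetric form on $H$. By Lemma B.1 it equals $y+y^*$ for a form $y$ on $H$. Then $h-y$ is an alternating null-homotopy. ∎

For $H=\mathbb Q^2$ the orbit set is $\operatorname{Ext}(\mathbb Q,\mathbb Z)/\mathbb Q^\times$, which has the cardinality of the continuum. All the corresponding manifolds have the homotopy type of the Moore space $M(\mathbb Q^2,2)$, and their classical intersection and linking forms vanish. By Corollary 4.1.2 they give a continuum of proper homotopy types.

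# Appendix A. Proof of Proposition 1.1.2

A matrix is *finite* if almost all of its entries vanish. A controlled form $\lambda$ is *almost nonsingular* if there is a controlled $\nu$ such that $\nu\lambda-1$ and $\lambda\nu-1$ are finite.

**Lemma A.1.** *An almost nonsingular alternating form on a free module $S$ is the orthogonal sum, in $\mathbf{ab}(T)$, of a form of finite rank and a nonsingular form.*

*Proof.* The kernel of $\lambda$ is a pure subgroup of the span of finitely many basis elements. We split it off and assume that $\lambda$ is injective.

The cokernel of the homomorphism $\lambda$ is finitely generated. A functional on it is a possibly infinite vector $x$ with $\lambda x=0$. Then $x=(1-\nu\lambda)x$ is finitely supported, so $x=0$. Hence the cokernel is finite, say of order $n$. In other words $S$ has index $n$ in its dual lattice $S^\#=\lambda^{-1}S^*\subset S\otimes\mathbb Q$.

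If $n=1$, then $\lambda^{-1}$ differs from $\nu$ by a finite matrix and we are done. Otherwise the values of $\lambda$ on $S^\#$ lie in $\frac1n\mathbb Z$ and are not all integers. Choose $x,y\in S^\#$ with the least positive value $t=\lambda(x,y)$. By division with remainder, $\langle x,y\rangle$ is an orthogonal summand of $S^\#$ and all values are multiples of $t$.

So $t^{-1}\langle x,y\rangle$ is an orthogonal summand of $S$, and $t^{-1}$ is an integer greater than 1. The projection onto this summand is a finite matrix. Its complement is almost nonsingular, with index $nt^2<n$. We conclude by induction. ∎

*Proof of Proposition 1.1.2.* We construct nonsingular controlled summands $P'_v$ of $P$ contained in $P_v$, starting with $P'_o=P$.

Suppose that $P'_v$ is given. It is free by Theorem 1.1.1, and almost all of its basis elements lie in some $P_u$, $u\in v^+$. After discarding finitely many more, they span mutually orthogonal submodules $S_u\subset P_u$. Each $S_u$ is almost nonsingular, as one sees by restricting the inverse of the form on $P'_v$. Let $P'_u\subset S_u$ be the nonsingular summand given by Lemma A.1. The orthogonal complement $D_v$ of $\bigoplus_{u\in v^+}P'_u$ in $P'_v$ is unimodular of finite rank.

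Any element of $P$ is orthogonal to $P_v$ for $|v|$ large. Hence $P$ is the sum of the $D_v$. Choose a symplectic basis of each $D_v$ and give it height $v$. The map $\bigoplus D_v\to P$ is a controlled bijective isometry, so its inverse, which is its adjoint, is controlled too. ∎

# Appendix B. Proof of Proposition 4.2.4

**Lemma B.1.** *An even symmetric integer-valued form on a countable abelian group can be written as $y+y^*$ for some bilinear form $y$.*

*Proof.* The quotient by the radical is a countable subgroup of a product of copies of $\mathbb Z$, so it is free [Fu, 19.2]. Choose an ordered basis, and take the upper triangular part of the form together with half of its diagonal. ∎

We use the subscripts $c$, $r$ and $a$ for column-finite, row-finite and arbitrary matrices. An arbitrary matrix can be multiplied on the left by a row-finite one and on the right by a column-finite one. Every matrix is a sum of two triangular ones, so there is an exact sequence of complexes of morphisms
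$$0\to\operatorname{Hom}_{\mathbf{ab}(T)}\to\operatorname{Hom}_c\oplus\operatorname{Hom}_r\to\operatorname{Hom}_a\to0.$$
It has two consequences.

- (i) If a column-finite and a row-finite chain map are $a$-homotopic, there is a controlled chain map which is $c$-homotopic to the first and $r$-homotopic to the second.
- (ii) A controlled chain map which is both a $c$-equivalence and an $r$-equivalence is a controlled equivalence. To see this, apply the sequence to the endomorphisms of its cone.

*Proof of Proposition 4.2.4.* Represent the two formations by $(d,\beta,\epsilon)$ and $(d',\beta',\epsilon')$ as in Lemma 1.3.3. We are given a $c$-equivalence $f\colon C\to C'$ which preserves $w$ and satisfies $f^*\Delta'f\simeq_a\Delta$. Let $g$ be a homotopy inverse. Multiplying by $\varphi'g^*$ gives $f\simeq_a\varphi'g^*\Delta$.

By (i) and (ii) we may assume that $f$ is a controlled equivalence and that $f\simeq_r\varphi'g^*\Delta$. Then
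$$f\varphi f^*\simeq_r\varphi'(fg)^*\simeq_r\varphi'.$$
After transporting the first pair along $f$, we thus have two pairs in the same group $Z(d)$. Both satisfy (N1) and (N2) for the same $w$, and there is a row-finite $h\colon G^*\to G$ with
$$\beta'-\beta=dh,\qquad\varphi'_3-\varphi_3=hd^*.$$
Let $b$ and $b'$ be their classes. We have to find an automorphism of $(A,w)$ which takes $b$ to $b'$.

The symmetric matrix $z=h+h^*+\epsilon'-\epsilon$ satisfies $zd^*=0$. Hence $\beta'-\beta=-d(h^*+\epsilon'-\epsilon)$ takes values in $dG$. By (N2) the diagonal of $\epsilon'-\epsilon$ is even, and so is that of $z$. Lemma B.1, applied to $G^*/d^*F^*$, gives $z=y+y^*$ with $dy=0$ and $yd^*=0$.

Write $y=y_c+y_r$. The matrix $k=h-y_r-y_c^*$ is row-finite and $k+k^*=\epsilon-\epsilon'$, so it is controlled. By Proposition 1.2.4,
$$b'-b=[dy_r+dy_c^*,\,0].$$

For a controlled chain map $\theta\colon C^*\to C$ put $S(\theta)=[\theta_2-\theta_3^*,0]$. By Proposition 1.2.4 this depends only on the controlled homotopy class of $\theta$. We take
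$$\theta_2=dy_r=-dy_c,\qquad\theta_3=y_rd^*=-y_cd^*,$$
so that $b'-b=S(\theta)$. Let $\phi\colon C\to C$ be the composite of $\theta$ with a controlled homotopy inverse of $\varphi$. It has a column-finite null-homotopy $m$ and a row-finite one $m'$:
$$\phi_2=dm=dm',\qquad\phi_3=md=m'd.$$
By (ii), $1+\phi$ induces an automorphism of $A$. This automorphism is the identity on $A_o$, so it preserves $w$. We have
$$(1+\phi)_*b=b+[\phi_2\beta+\beta\phi_3^*,\ \phi_3\epsilon+\epsilon\phi_3^*]+\phi_*b.$$
The middle term equals $S(\phi\varphi)=S(\theta)$, by Proposition 1.2.4 with $k=\epsilon\phi_3^*$. It remains to show that
$$\phi_*b=[\phi_2\beta\phi_3^*,\ \phi_3\epsilon\phi_3^*]=0.$$

The matrix $l=m\beta\phi_3^*$ is column-finite, and $dl=\phi_2\beta\phi_3^*$. Using $\phi_3^*=d^*m'^*$ and the equation which defines $Z(d)$ we get
$$l=-\phi_3\beta^*m'^*-\phi_3\epsilon\phi_3^*,\qquad l^*=\phi_3\beta^*m^*.$$
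Therefore
$$l+l^*+\phi_3\epsilon\phi_3^*=m'd\beta^*(m-m')^*=-m'(\beta+d\epsilon)\,d^*(m-m')^*=0,$$
since $(m-m')d=0$. This shows that $l$ is also row-finite, and that $\phi_*b=[dl,-l-l^*]=0$. ∎
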